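\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Impart}{Im}
\DeclareMathOperator{\sgn}{sgn}
\title[The rate of divergence of rearranged Fourier series]{The rate of everywhere divergence of decreasing\\ rearranged Fourier series on compact abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

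\begin{abstract}
Nielsen proved that every infinite compact abelian group carries a continuous function whose Fourier sums, arranged by decreasing size of the coefficients, are unbounded almost everywhere. We obtain divergence at every point, with a rate. If the dual group has infinitely many elements of one prime order, as for the Walsh system, then at every point the \(N\)-term sums of a generic continuous function infinitely often exceed any prescribed rate \(o(\log N)\). This is best possible. On all other infinite groups, including the circle, we prove the same with \(o(\log N/\log\log N)\). For arbitrary rearrangements we find the exact order on every group. In particular, \(\log^2N\) is the exact Weyl multiplier for rearrangements of the trigonometric and Walsh systems, which answers a question of Ul'yanov.
\end{abstract}

\maketitle

\section*{Introduction}
Adding the terms of a Fourier series with the largest coefficients first is optimal in \(L^2\), but it can behave very badly at individual points. Using ideas of Olevskii \cite{O75}, K\"orner found an \(L^2\) function on the circle, and then a continuous one, for which these sums are unbounded almost everywhere \cite{K96,K99}. He also treated the Walsh system \cite{K06}. Nielsen \cite{N26} recently showed that on every infinite compact abelian group such functions form a dense \(G_\delta\) in \(C(G)\).

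One may ask whether the exceptional null set can be removed, and how fast the sums can grow. By the Menshov--Rademacher theorem, the sum of \(N\) terms is \(o(\log N)\) almost everywhere. We show that a generic continuous function diverges at every point, at a rate which matches this bound for the Walsh system and its \(p\)-ary analogues. On the remaining groups the rate we obtain falls short of the bound by a factor \(\log\log N\).

Rates of this order were not known even for \(L^2\) functions and an arbitrary order of summation. For \(N\) rearranged characters and coefficients of unit \(\ell^2\) norm, the best lower bound for the maximal partial sum on a set of fixed measure was \(c\sqrt{\log N}\). It is due to Bochkarev \cite{B80} for the Walsh system and to Karagulyan \cite{Ka20} for the trigonometric system. K\"orner's finite Walsh polynomials give the same order; see \cite[Proposition~3.6]{N26} and the discussion after it. The order \(\log N\) was reached only for the \(L^2\) norm of the maximal sum: by Karagulyan \cite{Ka20}, from an example of Demeter \cite{D10}, and for the Walsh system by Lewko \cite{L26}. Accordingly, in Ul'yanov's problem \cite{U64} on Weyl multipliers for rearrangements of these systems, the answer was known only to lie between \(\log N\) and \(\log^2N\) \cite{Ka26}. We prove that it is \(\log^2N\).

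We start from a version of Lewko's example. Its maximal function is spread evenly, in the \(L^2\) sense, over about \(\log N\) different heights, so every level set loses a factor \(\sqrt{\log N}\). The new step is to make these heights equal. Unimodular common factors already play a role in \cite{N26}. Our common factor is a Gauss sum in new variables, whose modulus is the size of the kernel of a matrix depending affinely on the old ones. The key lemma prescribes this kernel with matrices of size only \(O(\log N)\). The same factor, applied on the Fourier side, makes the coefficients equal in modulus, and this lets us impose the decreasing order.

Section~\ref{sec:finite} contains the finite construction, and Section~\ref{sec:models} carries it to other groups. In Section~\ref{sec:bounded} we turn it into bounded polynomials whose threshold sums are large everywhere. The main theorems are deduced in Section~\ref{sec:category}.

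\section{Statements and conventions}

Let \(G\) be a compact Hausdorff abelian group. On any such group, \(\mu\) denotes Haar probability measure. Functions are complex-valued. For \(f\in L^2(G)\) and \(\delta>0\), put
\[
 T_\delta f=\sum_{|\widehat f(\gamma)|\geq\delta}\widehat f(\gamma)\gamma,
 \qquad
 N_f(\delta)=\#\{\gamma\in\widehat G:|\widehat f(\gamma)|\geq\delta\}.
\]
Thus \(T_\delta f\) is the partial sum of index \(N_f(\delta)\) in every decreasing arrangement of the Fourier series, however ties are broken. A \emph{weight} is a nondecreasing function \(w:\{0,1,2,\ldots\}\to[1,\infty)\). Define
\[
 \D_w(G)=\Bigl\{f\in C(G):
 \limsup_{\delta\downarrow0}\frac{|T_\delta f(x)|}{w(N_f(\delta))}=\infty
 \text{ for every }x\in G\Bigr\}.
\]
We say that \(G\) is of \emph{Walsh type} if, for some prime \(p\), the dual has infinitely many elements of order \(p\). For large \(N\), let
\[
 \rho_G(N)=\begin{cases}
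 \log N,&G\text{ of Walsh type},\\
 \log N/\log\log N,&\text{otherwise}.
 \end{cases}
\]

\begin{theorem}\label{thm:main}
Let \(G\) be infinite and let \(w\) be a weight.
\begin{enumerate}
\item If \(\liminf w(N)/\rho_G(N)=0\), then \(\D_w(G)\) is a dense \(G_\delta\) in \(C(G)\). For each finite \(F\subseteq\widehat G\), the same holds within the subspace of functions with \(\widehat f=0\) on \(F\).
\item If \(\liminf w(N)/\log N>0\), then for every \(f\in L^2(G)\) the upper limit in the definition of \(\D_w(G)\) is finite almost everywhere.
\end{enumerate}
In particular, if \(G\) is of Walsh type, then \(\D_w(G)\neq\varnothing\) if and only if \(\liminf w(N)/\log N=0\).
\end{theorem}

Already for \(w=1\), this strengthens \cite[Theorem~1.1]{N26} from almost every point to every point. When the order of summation may be chosen freely, there is no gap on any group.

\begin{theorem}\label{thm:weyl}
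Let \(G\) be infinite and let \(w\) be a weight. The following are equivalent.
\begin{enumerate}
\item \(\liminf w(N)/\log^2N=0\).
\item There are distinct characters \(\gamma_k\) and numbers \(a_k\) such that \(\sum_k|a_k|^2w(k)<\infty\) and the partial sums of \(\sum_k a_k\gamma_k\) are unbounded almost everywhere.
\end{enumerate}
If \(\widehat G\) is countable, the sequence \((\gamma_k)\) may be taken to enumerate \(\widehat G\).
\end{theorem}

We write \(e(t)=e^{2\pi it}\), \(e_q(a)=e(a/q)\) and \(\T=\mathbb R/\Z\). The positive constants \(c,C\) may change from line to line and depend at most on a prime \(p\). For a character polynomial \(P\), let \(T^*P=\max_{\delta>0}|T_\delta P|\). An \emph{ordered polynomial} \(f\) is a character polynomial together with a linear order on its spectrum. Its maximal function is
\[
 f^*(x)=\max_I\Bigl|\sum_{\gamma\in I}\widehat f(\gamma)\gamma(x)\Bigr|,
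\]
where \(I\) runs over the intervals of that order.

We quote two results. The first is the Menshov--Rademacher theorem \cite{KS89}. Orthogonal functions \(F_1,\ldots,F_m\) satisfy
\begin{equation}\label{eq:MR}
 \Bigl\|\max_{k\leq l}|F_k+\cdots+F_l|\Bigr\|_2
 \leq C\log(m+1)\,\|F_1+\cdots+F_m\|_2,
\end{equation}
and an orthonormal series converges almost everywhere if its coefficients satisfy \(\sum|a_k|^2\log^2(k+1)<\infty\). The second is Spencer's theorem \cite{S85}. If \(r\leq m\) and \(|a_{lj}|\leq1\) for \(l\leq m\), \(j\leq r\), then there are signs \(\sigma_j\) with
\begin{equation}\label{eq:Spencer}
 \max_l\Bigl|\sum_{j=1}^r\sigma_ja_{lj}\Bigr|\leq C\sqrt{r\log(2m/r)}.
\end{equation}
The case of complex entries follows from the real case by doubling \(m\).

\section{The finite construction on products of cyclic groups}\label{sec:finite}

\subsection{Statement and notation}

\begin{theorem}\label{thm:finite}
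Let \(p\) be a prime. For every \(n\geq1\) there are \(d\leq Cn\) and an ordered polynomial \(f\) on \(\F_p^d\) such that \(\|\widehat f\|_\infty\leq p^{-d/2}\) and
\begin{equation}\label{eq:large}
 \mu\{f^*\geq cn\}\geq c.
\end{equation}
\end{theorem}

Put \(q=p\) if \(p\) is odd, and \(q=4\) if \(p=2\). Let \(L=3n\) and
\[
 R=(\Z/q\Z)[X]/(X^L).
\]
We write \(u=\sum_{k<L}u_kX^k\) with digits \(u_k\in\{0,\ldots,q-1\}\), and set \(\psi(u)=e_q(u_{L-1})\). The additive characters of \(R\) are the maps \(u\mapsto\psi(\xi u)\), \(\xi\in R\). For \(0\leq i<L\), let
\[
 R_i=X^i+X^{i+1}R,\qquad |R_i|=q^{L-1-i}.
\]
Each \(u\in R_i\) is \(X^i\) times a unit. Hence \(|uR|=q^{L-i}\), and the product \(tu\) determines the first \(L-i\) digits of \(t\).

\subsection{Matrices with a prescribed kernel}

Multiplication by \(u\in R_i\) has a kernel of size \(q^i\). We need a family of matrices of comparable size whose kernels behave in the opposite way. A map is called \emph{affine} if it is a constant plus an additive map.

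\begin{lemma}\label{lem:kernel}
There are integers \(D\leq Cn\) and \(\nu\), a random set \(\Omega\subseteq R\), and a random affine map \(u\mapsto Z_u\) from \(R\) to the \(D\times D\) matrices over \(\F_p\), such that for every \(u\in R_i\):
\begin{enumerate}
\item \(\Prob\{u\in\Omega\}=\alpha_i\), where \(\alpha_i\geq1/(2p)\) depends only on \(i\);
\item if \(u\in\Omega\), then \(|\ker Z_u|=q^{\nu-i}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(B=p^\beta\) be the least power of \(p\) with \(B^2\geq L\). Reduce the digits of \(u\) modulo \(p\), append zeros, and cut the result into consecutive blocks \(u^{(0)},\ldots,u^{(B-1)}\in\F_p^B\). Suppose that \(u\in R_i\), where \(i=aB+b\) and \(0\leq b<B\). Then \(u^{(k)}=0\) for \(k<a\), and \(y=u^{(a)}\) satisfies \(y_0=\cdots=y_{b-1}=0\) and \(y_b=1\).

Choose, independently and uniformly, a linear form \(\phi\) on \(\F_p^B\) and, for \(0\leq k<B\), a linear map \(h_k\) from the blocks \((u^{(0)},\ldots,u^{(k)})\) to \(\F_p^{\beta+1}\). Put \(u\) in \(\Omega\) if
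\[
 \phi(u^{(a)})=1\qquad\text{and}\qquad h_k(u)\neq0\quad(a\leq k<B).
\]
This has probability \(p^{-1}(1-1/(pB))^{B-a}\geq1/(2p)\), which proves (1). We now define two affine families and compute their nullities at \(u\in\Omega\cap R_i\).

\emph{The coarse matrix.}
For each \(k<B\), take the diagonal matrix with entries \(1-\ell\cdot h_k(u)\), \(\ell\in\F_p^{\beta+1}\). It is the identity if \(k<a\), and it has exactly \(B\) zero diagonal entries if \(k\geq a\). The direct sum of three copies of each of these matrices has size \(3pB^2\) and nullity
\begin{equation}\label{eq:coarse}
 3B(B-a).
\end{equation}

\emph{The fine matrix.}
For \(0\leq r<2B\) we define a \(2B\times2B\) matrix \(Y_r(v)\), linear in \(v\in\F_p^B\). If \(r\geq B\), let \(Y_r(v)=\phi(v)I_{2B}\). If \(r<B\), embed \(\F_p^{r+1}\) linearly in the field with \(p^{2B-r}\) elements. Let \(Y_r(v)\) be the direct sum of \(\phi(v)I_r\) and multiplication in that field by the element
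\[
 (v_0,\ldots,v_{r-1},\,v_r-\phi(v)).
\]
For \(v=y\) we have \(\phi(y)=1\), so this element vanishes exactly when \(r=b\). Thus \(Y_b(y)\) has nullity \(2B-b\), and all the other \(Y_r(y)\) are invertible.

Form a matrix with \(2B\) block rows and \(2B\) block columns, numbered from zero. Place \(Y_r(u^{(k)})\) in position \((r,r+k)\) whenever \(0\leq k<B\) and \(r+k<2B\), and zero elsewhere. This matrix has size \(4B^2\) and is additive in \(u\). Its first \(a\) block columns and last \(a\) block rows vanish. Deleting them leaves a block upper triangular matrix with diagonal
\[
 Y_0(y),\ldots,Y_{2B-a-1}(y).
\]
Since \(2B-a>B>b\), exactly one of these blocks is singular. The nullity of a block triangular matrix with a single singular diagonal block equals the nullity of that block: the later coordinates of a kernel vector vanish, and the earlier ones are found by back substitution. The fine matrix therefore has nullity
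\begin{equation}\label{eq:fine}
 2Ba+(2B-b).
\end{equation}

By \eqref{eq:coarse} and \eqref{eq:fine}, the direct sum of the two matrices has nullity \(\nu-i\), where \(\nu=3B^2+2B\). Let \(Z_u\) be this direct sum if \(q=p\), and two copies of it if \(q=4\).
\end{proof}

The lemma produces the common factor. Let \(V=\F_p^D\times\F_p^D\). Since \(Z_u\) is affine in \(u\), there are functions \(\kappa:V\to\mathbb C\), with \(|\kappa|=1\), and \(\theta:V\to R\) such that
\[
 e_p(\eta_1\cdot Z_u\eta_2)=\kappa(\eta)\psi(\theta(\eta)u),
 \qquad \eta=(\eta_1,\eta_2)\in V.
\]
Define
\[
 \Psi(u,z)=|V|^{-1/2}\sum_{\eta\in V}\kappa(\eta)\psi(\theta(\eta)u)\,e_p(\eta\cdot z),
 \qquad u\in R,\ z\in V.
\]

\begin{lemma}\label{lem:Psi}
For every \(u\) we have \(\E_z|\Psi(u,z)|^2=1\). If \(u\in\Omega\cap R_i\), then \(|\Psi(u,\cdot)|\) equals \(q^{\nu-i}\) on a set of measure \(q^{-2(\nu-i)}\) and vanishes elsewhere.
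\end{lemma}

\begin{proof}
The first claim is Parseval's identity. Summing over \(\eta_1\) shows that \(\Psi(u,z)\) is the sum of \(e_p(\eta_2\cdot z_2)\) over the solutions of \(Z_u\eta_2=-z_1\). These form a coset of \(\ker Z_u\), if there are any. Hence \(|\Psi(u,z)|\) is \(0\) or \(|\ker Z_u|\), and the first claim determines the measure.
\end{proof}

\subsection{A triangular sum}

The next identity is a form of the computation in \cite[Section~4.1]{L26}, where \(q=4\). For \(s\in R\) and \(0\leq a<q\), put
\[
 [s]=\sum_{k<n}s_kq^{-k},\qquad \omega(a)=\sum_{b=1}^a\sin(2\pi b/q).
\]
Then \(\omega\geq0\), and \(\omega(1)>0\) because \(q\geq3\).

\begin{lemma}\label{lem:sum}
Let \(u\in R_i\), \(t\in R\), \(0\leq j<L\), and \(k=L-1-i-j\). Then
\[
 -\Impart\sum_{\lambda\in R_j}\E_{s\in R}\,1_{[s]<[t]}\,\psi(\lambda u(s-t))
 =\begin{cases}q^{i-1}\omega(t_k),&0\leq k<n,\\0,&\text{otherwise}.\end{cases}
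\]
\end{lemma}

\begin{proof}
If \(k<0\), then \(\lambda u=0\) and the sum is real. Let \(k\geq0\). The sum over \(\lambda\in X^j+X^{j+1}R\) vanishes unless \(X^{j+1}u(s-t)=0\), that is, unless \(s\) and \(t\) have the same digits in positions below \(k\). In that case it equals \(q^{L-1-j}e_q(s_k-t_k)\).

If \(k\geq n\), these \(s\) have \([s]=[t]\) and contribute nothing. If \(k<n\), those with \(s_k>t_k\) are excluded, and those with \(s_k=t_k\) contribute a real number. For each value \(s_k<t_k\), the corresponding set of \(s\) has measure \(q^{-k-1}\). The formula follows because \(L-1-j-k=i\).
\end{proof}

\subsection{Equalizing heights and coefficients}

Let \(A\) be a finite abelian group. For \(E\subseteq A\) and \(\Lambda\subseteq\widehat A\), let \(Q(E,\Lambda)\) be the maximum of
\begin{equation}\label{eq:Q}
 \Bigl|\sum_{x\in A}\ \sum_{\gamma:\,s(\gamma)<t(x)}h(x)a(\gamma)\gamma(x)\Bigr|
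\end{equation}
over all functions with \(|h|\leq1_E\) and \(|a|\leq1_\Lambda\), and all real \emph{labels} \(s(\gamma)\) and \(t(x)\).

\begin{proposition}\label{prop:flat}
For \(A=R^2\times V^2\) there are nonempty sets \(E\) and \(\Lambda\) with
\[
 Q(E,\Lambda)\geq cn\,(|A|\,|E|\,|\Lambda|)^{1/2}.
\]
\end{proposition}

\begin{proof}
Take two independent copies of the objects above, and mark the second with primes. Define
\begin{align*}
 g(x,y)&=\sum_{j<2n}q^{j-L}\sum_{\lambda\in R_j\cap\Omega'}\ \sum_{\xi\in\lambda R}\psi(\xi x+\lambda y),\\
 f(x,y,z,z')&=\Psi(x,z)\,\kappa'(z')\,g\bigl(x,y+\theta'(z')\bigr).
\end{align*}
Each \(j\) contributes at most \(q^{2j-2L}q^{L-1-j}q^{L-j}=1/q\) to \(\|g\|_2^2\). By Lemma~\ref{lem:Psi},
\begin{equation}\label{eq:norm}
 \|f\|_2^2=\|g\|_2^2\leq n.
\end{equation}

\emph{The coefficients.}
The Fourier coefficient of \(z'\mapsto\kappa'(z')\psi(\lambda\theta'(z'))\) at \(\eta'\) is \(|V|^{-1/2}\Psi'(\lambda,-\eta')\). So the term \((\xi,\lambda)\) of \(g\) gives rise to the frequencies
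\[
 (\xi+\theta(\eta),\lambda,\eta,\eta'),\quad\text{with coefficients}\quad
 q^{j-L}|V|^{-1}\kappa(\eta)\Psi'(\lambda,-\eta').
\]
Such a frequency determines \(\xi,\lambda,\eta,\eta'\), so no two terms combine. By Lemma~\ref{lem:Psi}, all nonzero coefficients of \(f\) have the same modulus \(\tau=q^{\nu-L}/|V|\). Let \(\Lambda\) be the spectrum of \(f\). Give the frequency above the label \([s]\), where \(\xi=s\lambda\). This is well defined because \(L-j>n\).

\emph{The set \(E\).}
Let \(E\) consist of the points \((x,y,z,z')\) such that \(x\in R_i\cap\Omega\) for some \(i\) with \(n\leq i<2n\), and
\[
 \Psi(x,z)\neq0,\qquad y+\theta'(z')=-tx\ \text{ for some }t\in R.
\]
Give such a point the label \([t]\), which is well defined because \(L-i>n\). Measuring successively in \(x\), \(y\) and \(z\), we get
\begin{equation}\label{eq:measure}
 \mu(E)\leq\sum_{n\leq i<2n}q^{-1-i}\,q^{-i}\,q^{-2(\nu-i)}\leq nq^{-2\nu}.
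\end{equation}

\emph{The partial sums.}
At a point of \(E\), let \(S\) be the sum of the terms of \(f\) whose labels are smaller than the label of the point. Since \(|\lambda R|=q^{L-j}\), we have \(S=\Psi(x,z)\kappa'(z')\Sigma(x,t)\), where
\[
 \Sigma(x,t)=\sum_{j<2n}\ \sum_{\lambda\in R_j\cap\Omega'}\E_s\,1_{[s]<[t]}\,\psi(\lambda x(s-t)).
\]
For \(x\in R_i\cap\Omega\), the condition on \(y\) has probability \(q^{-i}\), and \(\E_z|\Psi(x,z)|=q^{i-\nu}\). Therefore
\[
 \int_E|S|\,d\mu=q^{-L-\nu}\sum_{n\leq i<2n}\ \sum_{x\in R_i\cap\Omega}\E_t|\Sigma(x,t)|.
\]
For each \(i\) here and each \(0\leq k<n\), the index \(j=L-1-i-k\) lies in \([0,2n)\). By Lemmas~\ref{lem:kernel} and~\ref{lem:sum}, the mean of \(-\Impart\Sigma(x,t)\) over \(\Omega'\) is
\[
 q^{i-1}\sum_{k<n}\alpha_{L-1-i-k}\,\omega(t_k).
\]
Its average over \(t\) is at least \(cnq^i\). Averaging also over \(\Omega\), we find that the expectation of \(\int_E|S|\,d\mu\) is at least \(cn^2q^{-\nu}\). Fix an outcome for which the integral is this large. Then \eqref{eq:norm} and \eqref{eq:measure} give
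\[
 \int_E|S|\,d\mu\geq cn\,\mu(E)^{1/2}\|f\|_2.
\]
The left side is at most \(\tau Q(E,\Lambda)/|A|\), and \(\|f\|_2=\tau|\Lambda|^{1/2}\).
\end{proof}

\subsection{Filling the group and its dual}

We enlarge \(E\) and \(\Lambda\) by random translations, in the manner of Stein's maximal principle \cite{St61}.

\begin{lemma}\label{lem:fill}
For nonempty \(E\subseteq A\) and \(\Lambda\subseteq\widehat A\),
\[
 Q(A,\Lambda)\geq\tfrac14(|A|/|E|)^{1/2}Q(E,\Lambda),\qquad
 Q(E,\widehat A)\geq\tfrac14(|A|/|\Lambda|)^{1/2}Q(E,\Lambda).
\]
\end{lemma}

\begin{proof}
The definition of \(Q\) is symmetric under duality, once the signs of the labels are reversed. So it suffices to prove the first inequality.

Fix extremal \(h,a,s,t\), and let \(m=\lceil|A|/(2|E|)\rceil\). Choose \(y_1,\ldots,y_m\in A\) and unimodular numbers \(\zeta_1,\ldots,\zeta_m\), all independent and uniform. Put
\[
 a'(\gamma)=a(\gamma)\sgn\Bigl(\sum_l\zeta_l\overline{\gamma(y_l)}\Bigr).
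\]
If \(x\in E\) and \(x+y_j\) lies in no \(E+y_l\) with \(l\neq j\), set \(h'(x+y_j)=\overline{\zeta_j}h(x)\) and \(t'(x+y_j)=t(x)\). For given \(x\) and \(j\), this happens with probability \(\chi=(1-|E|/|A|)^{m-1}\geq1/2\). Set \(h'=t'=0\) at all other points.

By rotation invariance and symmetry, for any fixed \(y_l\) and \(\gamma\),
\[
 \E_\zeta\Bigl[\overline{\zeta_j}\gamma(y_j)\sgn\Bigl(\sum_l\zeta_l\overline{\gamma(y_l)}\Bigr)\Bigr]
 =\frac1m\E\Bigl|\sum_l\zeta_l\Bigr|.
\]
Hence the expectation of the sum in \eqref{eq:Q} for \(h',a',s,t'\) is \(\chi\,\E|\sum\zeta_l|\) times the original sum. The second and fourth moments give \(\E|\sum\zeta_l|\geq(m/2)^{1/2}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let \(A=R^2\times V^2\), so that \(\log|A|\leq Cn\). Proposition~\ref{prop:flat} and Lemma~\ref{lem:fill} give \(Q(A,\widehat A)\geq cn|A|^{3/2}\). Take extremal data, and order the polynomial \(f=|A|^{-1/2}\sum_\gamma a(\gamma)\gamma\) by increasing label. Then \(\|f^*\|_1\geq cn\), while \(\|f^*\|_2\leq Cn\) by \eqref{eq:MR}. The Paley--Zygmund inequality gives \eqref{eq:large}. If \(p\) is odd, then \(A\cong\F_p^d\) and we are done.

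For \(p=2\) we remove the factors \(\Z/4\Z\) by Lewko's substitution \cite[Section~4.1]{L26}. If \(v_1,v_2,v_3\in\{0,1\}\) are independent uniform bits, then \(z=v_1+2v_2+v_3\) is uniform modulo four. For \(h=0,1,2,3\), the functions \(e_4(v_3)e_4(hz)\) are
\[
 e_4(v_3),\qquad(-1)^{v_2+v_3}e_4(v_1),\qquad(-1)^{v_1}e_4(-v_3),\qquad(-1)^{v_2}e_4(-v_1).
\]
Each has two Walsh coefficients of modulus \(2^{-1/2}\), and the four spectra are disjoint. Make this substitution in each of the \(2L\) factors, and list consecutively the terms that come from one character of \(A\). The old interval sums reappear, multiplied by a unimodular function, so \eqref{eq:large} persists. The order of the group is multiplied by \(2^{2L}\), and the coefficients are multiplied in modulus by \(2^{-L}\).
\end{proof}

\section{Finite models and passage to compact abelian groups}\label{sec:models}

\subsection{Two transfer lemmas}

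The first lemma replaces each character by a block of characters on another group.

\begin{lemma}\label{lem:subst}
Let \(f\) be an ordered polynomial on a finite abelian group \(A\), with \(\|f\|_2\leq1\) and \(\log|A|\leq Cn\), which satisfies \eqref{eq:large}. Let \(H\) be a compact abelian group, \(\Theta:H\to A\) a measure-preserving map, and \(W\) a unimodular function on \(H\). Suppose that the sets \(S_\gamma\subseteq\widehat H\), \(\gamma\in\widehat A\), are disjoint, that \(S_\gamma\) contains the spectra of \(W\cdot(\gamma\circ\Theta)\) and of a polynomial \(\varphi_\gamma\), and that
\[
 \|\varphi_\gamma-W\cdot(\gamma\circ\Theta)\|_2\leq1/n.
\]
Then, for large \(n\), the polynomial \(F=\sum_\gamma\widehat f(\gamma)\varphi_\gamma\), ordered block by block, satisfies \eqref{eq:large} with \(c/2\) in place of \(c\).
\end{lemma}

\begin{proof}
The errors \(\varphi_\gamma-W\cdot(\gamma\circ\Theta)\) are orthogonal. By \eqref{eq:MR}, we have \(F^*\geq f^*\circ\Theta-r\) for a function \(r\) with \(\|r\|_2\leq C\). Now apply Chebyshev's inequality.
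\end{proof}

We say that a continuous homomorphism \(\iota:G\to H\) \emph{separates} a set \(S\subseteq\widehat H\) if the characters \(\gamma\circ\iota\), \(\gamma\in S\), are distinct.

\begin{lemma}\label{lem:pull}
Suppose that \(\iota\) separates the spectrum of an ordered polynomial \(F\) on \(H\). For each \(y\in H\), the polynomial \(f(x)=F(y+\iota(x))\) has the same coefficient moduli as \(F\), and \(T^*f(x)=T^*F(y+\iota(x))\). Given \(\lambda>0\), one can choose \(y\) so that \(\mu\{f^*\geq\lambda\}\geq\mu\{F^*\geq\lambda\}\).
\end{lemma}

\begin{proof}
The coefficient of \(f\) at \(\gamma\circ\iota\) is \(\widehat F(\gamma)\gamma(y)\), and \(f^*(x)=F^*(y+\iota(x))\) in the induced order. The average of \(\mu\{f^*\geq\lambda\}\) over \(y\) equals \(\mu\{F^*\geq\lambda\}\).
\end{proof}

\subsection{The circle model}

For an integer \(J\geq0\) and \(a\in\{0,1,2\}\), define
\[
 \Phi_a(y)=e\bigl(J\{3y\}^2/2\bigr)\,e_3(a\lfloor3y\rfloor),\qquad y\in\T,
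\]
where the braces denote the fractional part. Splitting \(\T\) into thirds shows that \(\widehat\Phi_a(k)=0\) unless \(k\equiv a\pmod3\), and in that case
\begin{equation}\label{eq:Phi}
 \widehat\Phi_a(k)=\int_0^1e(Jv^2/2-kv/3)\,dv.
\end{equation}
The tensor products \(\Phi_\gamma=\Phi_{\gamma_1}\otimes\cdots\otimes\Phi_{\gamma_d}\), \(\gamma\in\F_3^d\), have the form \(W\cdot(\gamma\circ\Theta)\) on \(\T^d\). Their spectra lie in the disjoint sets \(\gamma+3\Z^d\). A large \(J\) makes their coefficients nearly equal in modulus.

\begin{proposition}\label{prop:circle}
For every large \(n\) there are a power \(M\) of \(3\), with \(\log M\leq Cn\log n\), and an ordered polynomial \(f\) on \(\T\) with spectrum in \([0,M)\), such that \(\|\widehat f\|_\infty\leq M^{-1/2}\) and \eqref{eq:large} holds.
\end{proposition}

\begin{proof}
Let \(J\geq3\) be a power of \(3\). For \(0\leq k<3J\), put \(t=k/(3\sqrt J)\). The integral in \eqref{eq:Phi} has modulus
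\[
 J^{-1/2}\Bigl|\int_{-t}^{\sqrt J-t}e(v^2/2)\,dv\Bigr|
 \geq J^{-1/2}\Bigl(1-\frac C{1+t}-\frac C{1+\sqrt J-t}\Bigr).
\]
Here we used that the complete Fresnel integral has modulus one and that its tail beyond \(t\geq0\) is \(O(1/(1+t))\).

Let \(\varphi_a\) have as its spectrum the \(J\) integers \(k\equiv a\pmod3\) in \([0,3J)\), with coefficients of modulus \(J^{-1/2}\) and the same arguments as \(\widehat\Phi_a(k)\). Then \(\|\varphi_a\|_2=\|\Phi_a\|_2=1\) and \(\langle\varphi_a,\Phi_a\rangle\geq1-CJ^{-1/2}\log J\). Hence \(\|\varphi_a-\Phi_a\|_2\leq CJ^{-1/6}\).

Take the polynomial of Theorem~\ref{thm:finite} for \(p=3\). The \(d\)-fold tensor products of the \(\varphi_a\) are within \(CdJ^{-1/6}\) of the \(\Phi_\gamma\). This is at most \(1/n\) for a suitable \(J\leq Cn^{12}\). Lemma~\ref{lem:subst} gives a polynomial on \(\T^d\) with spectrum in \([0,3J)^d\) and coefficients of modulus at most \((3J)^{-d/2}\). Apply Lemma~\ref{lem:pull} with \(\iota(x)=(x,3Jx,\ldots,(3J)^{d-1}x)\), and put \(M=(3J)^d\).
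\end{proof}

\subsection{Reduction through the dual group}

The following dichotomy is a variant of the reduction in \cite[Section~3]{N26}.

\begin{lemma}\label{lem:dual}
Let \(G\) be infinite. If \(G\) is of Walsh type, with prime \(p\), then for every \(d\) some homomorphism \(G\to\F_p^d\) separates all characters of \(\F_p^d\). Otherwise, every finite subset of \(\Z^d\) is separated by some homomorphism \(G\to\T^d\).
\end{lemma}

\begin{proof}
In the first case, use \(d\) independent characters of order \(p\). In the second, \(\widehat G\) is infinite and contains no infinite elementary abelian subgroup. It therefore does not have bounded exponent \cite[Lemma~3.9]{N26}. Use \((\chi,\chi^J,\ldots,\chi^{J^{d-1}})\), where \(J\) is large and \(\chi\) has infinite or sufficiently large order.
\end{proof}

If no control of the individual coefficients is required, the transfer loses only a constant.

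\begin{proposition}\label{prop:allG}
Let \(G\) be infinite. For every large \(N\) there is an ordered polynomial \(f\) on \(G\), with at most \(N\) terms, such that
\[
 \|f\|_2\leq1,\qquad\mu\{f^*\geq c\log N\}\geq c.
\]
If \(G=\T\), its spectrum may be taken in \([1,N]\).
\end{proposition}

\begin{proof}
It suffices to obtain \eqref{eq:large}, for all large \(n\), with at most \(C^n\) terms. For groups of Walsh type this follows from Theorem~\ref{thm:finite} and Lemmas~\ref{lem:pull} and~\ref{lem:dual}.

For the other groups, take \(p=3\) and \(J=0\). By \eqref{eq:Phi}, \(|\widehat\Phi_a(k)|\leq C/(1+|k|)\). Thus \(\sum_k|\widehat\Phi_\gamma(k)|^{3/2}\leq C_1^n\) for a constant \(C_1\geq1\). Let \(\varphi_\gamma\) consist of the terms of \(\Phi_\gamma\) with coefficients of modulus at least \((4C_1)^{-2n}\). There are at most \(C^n\) of them, their frequencies satisfy \(\max_i|k_i|\leq C^n\), and
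\[
 \|\varphi_\gamma-\Phi_\gamma\|_2^2\leq(4C_1)^{-n}C_1^n=4^{-n}.
\]
Lemma~\ref{lem:subst} gives a suitable polynomial on \(\T^d\), and Lemmas~\ref{lem:pull} and~\ref{lem:dual} move it to \(G\).

For the last assertion, let \(S\) be the spectrum of this polynomial on \(\T^d\). Choose a prime \(m\leq C^n\) larger than \(|S|^2\) and than \(2|k_i|\) for all \(k\in S\) and all \(i\). A random homomorphism \(\Z/m\Z\to\T^d\) identifies two given elements of \(S\) with probability \(1/m\), so some homomorphism separates \(S\). This moves the polynomial to \(\Z/m\Z\).

As in \cite{Ka26}, we return to the circle through the step functions \(e_m(a\lfloor my\rfloor)\). They have spectra in \(a+m\Z\), and their coefficients at \(k\neq0\) are at most \(m/|k|\) in modulus. Truncation to \(|k|\leq Cn^2m\) thus causes an error of at most \(1/n\). Apply Lemma~\ref{lem:subst} and multiply by a character.
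\end{proof}

\section{Construction of bounded polynomials with large sums everywhere}\label{sec:bounded}

In this section \(H\) is either \(K_p=\prod_{j\geq0}\F_p\) or \(\T\). In the second case we set \(p=3\). Let \(\ell(n)=n\) for \(K_p\), and \(\ell(n)=n\log(2n)\) for \(\T\). The letters \(M,M'\) denote powers of \(p\).

For \(k=\sum_jk_jp^j\geq0\), put \(\chi_k(x)=e_p(\sum_jk_jx_j)\) on \(K_p\), and \(\chi_k(x)=e(kx)\) on \(\T\). In both cases there is an endomorphism \(D_M\) of \(H\), a shift or a dilation, such that
\[
 \chi_{j+Mk}=\chi_j\cdot(\chi_k\circ D_M)\qquad(0\leq j<M).
\]
The \emph{cells of order \(M\)} are the intervals \([j/M,(j+1)/M)\) in \(\T\), or the cylinders in \(K_p\) given by the first \(\log_pM\) coordinates.

Let \(\cF_M\) be the class of ordered polynomials \(\sum_{k<M}a_k\chi_k\) with \(|a_k|\leq M^{-1/2}\). It is invariant under translation and admits two operations.

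\emph{Products.} If \(u\in\cF_M\) and \(g\in\cF_{M'}\), then \(u\cdot(g\circ D_M)\in\cF_{MM'}\). One lexicographic order makes its maximal function at least \(|u|\cdot(g^*\circ D_M)\). The other makes it at least \(u^*\cdot|g\circ D_M|\).

\emph{Concatenation.} Let \(f_0,\ldots,f_{r-1}\in\cF_M\), and let \(r'\) be the least power of \(p\) with \(r'\geq r\). Then \((r')^{-1/2}\sum_j\chi_{jM}f_j\) belongs to \(\cF_{r'M}\). Ordered block by block, it has maximal function at least \((pr)^{-1/2}\max_jf_j^*\).

We will also need elements of \(\cF_M\) that are large on a given small set.

\begin{lemma}\label{lem:local}
Let \(U\) be a union of cells of order \(M\), with \(\mu(U)\leq\varepsilon\leq1\). There are \(u_1,\ldots,u_9\in\cF_M\) such that \(\max_j|u_j|\geq c_1\varepsilon^{-1/4}\) on \(U\), where \(c_1>0\) is absolute.
\end{lemma}

\begin{proof}
On \(K_p\), let \(K\) be the indicator of the cell containing zero, and put all cells of \(U\) in one class. On \(\T\), let
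\[
 K(x)=\Bigl(\frac{\sin\pi mx}{m\sin\pi x}\Bigr)^2,\qquad m=\frac{M+1}2,
\]
and sort the cells of \(U\) into nine classes by their index modulo nine. This kernel has spectrum in \(|k|\leq(M-1)/2\) and coefficients at most \(2/M\). Moreover, \(K(x)\geq2/3\) for \(|x|\leq1/(2M)\), and \(K(x)\leq(Mx)^{-2}\) for \(|x|\leq1/2\).

Let \(x_1,\ldots,x_r\) be the centres of the cells in one class, so that \(r\leq\varepsilon M\). On \(K_p\), any point of a cell may serve as its centre. For arbitrary signs, \(u=\sum_j\sigma_jK(\cdot-x_j)\) satisfies
\[
 |u|\geq\frac23-2\sum_{l\geq1}(8l)^{-2}>\frac12
\]
on the cells of the class. Also \(|\widehat u(\gamma)|\leq(2/M)|\sum_j\sigma_j\overline{\gamma(x_j)}|\), and only \(M\) characters occur. By \eqref{eq:Spencer}, suitable signs give \(\|\widehat u\|_\infty\leq C\varepsilon^{1/4}M^{-1/2}\). Rescale \(u\) and, on \(\T\), multiply it by \(\chi_{(M-1)/2}\). For empty classes use the zero polynomial.
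\end{proof}

To remove the exceptional set, we cover it with an amplified example of half the size.

\begin{lemma}\label{lem:every}
For every \(n=2^i\) there is \(g_n\in\cF_{M_n}\), with \(\log M_n\leq C\ell(n)\), such that \(g_n^*\geq cn\) everywhere on \(H\).
\end{lemma}

\begin{proof}
Fix \(\varepsilon\in(0,1)\) with \(c_1\varepsilon^{-1/4}\geq2(18p)^{1/2}\). For large \(n\), Theorem~\ref{thm:finite} or Proposition~\ref{prop:circle} gives a polynomial satisfying \eqref{eq:large}. For \(r\) independent random translates of it, the set where all \(r\) maximal functions are below \(cn\) has expected measure at most \((1-c)^r\). Concatenating a bounded number of translates, we obtain \(f\in\cF_M\) with
\[
 \log M\leq C\ell(n),\qquad\mu\{f^*<2c_2n\}\leq\varepsilon,
\]
where \(c_2>0\) depends only on \(p\).

Let \(U\) be the union of the cells of order \(M^2\) contained in \(\{f^*<2c_2n\}\). On each cell of this order, \(f^*\) oscillates by at most \(2\pi\): it is constant there on \(K_p\), and has Lipschitz constant at most \(2\pi M^{3/2}\) on \(\T\). Hence \(f^*\geq c_2n\) outside \(U\), provided that \(n\geq n_0\) for a constant \(n_0\geq2\).

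Put \(c_3=\min\{1/n_0,\,c_1c_2(18p)^{-1/2}\}\). We construct \(g_n\) by induction so that \(g_n^*\geq c_3n\). For \(n<n_0\), take \(g_n=1\) and \(M_n=1\). For \(n\geq n_0\), write \(M'=M_{n/2}\). Apply Lemma~\ref{lem:local} to \(U\), obtaining \(u_j\in\cF_{M^2}\), and to all of \(H\), obtaining \(v_j\in\cF_{MM'}\). The eighteen products
\[
 u_j\cdot(g_{n/2}\circ D_{M^2}),\qquad f\cdot(v_j\circ D_M)\qquad(1\leq j\leq9)
\]
belong to \(\cF_{M^2M'}\). At each point of \(U\), one of the first nine has maximal function at least \(c_1\varepsilon^{-1/4}c_3n/2\). At each other point, one of the last nine has maximal function at least \(c_1c_2n\). Their concatenation \(g_n\) therefore satisfies \(g_n^*\geq c_3n\) everywhere. Finally, \(\log M_n\leq\log M_{n/2}+C\ell(n)\), which sums to \(\log M_n\leq C\ell(n)\).
\end{proof}

It remains to make the polynomial bounded and its order decreasing.

\begin{proposition}\label{prop:bounded}
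Let \(G\) be infinite. For every large \(N\) there is a polynomial \(P\) on \(G\), with at most \(N\) terms, such that \(\|P\|_\infty\leq1\) and
\[
 T^*P(x)\geq c\rho_G(N)\qquad\text{for every }x\in G.
\]
\end{proposition}

\begin{proof}
Take \(H=K_p\) if \(G\) is of Walsh type with prime \(p\), and \(H=\T\) otherwise. Let \(g=g_n\) be given by Lemma~\ref{lem:every}.

\emph{Equal moduli.}
Every point of a disc is the midpoint of two points of its boundary. So \(g=(g'+g'')/2\), where all \(M_n\) coefficients of \(g'\) and \(g''\) have modulus \(M_n^{-1/2}\). Extend the order of \(g\) to all these frequencies. Concatenate \(g'\) with \(p-1\) copies of \(g''\), and put \(M=pM_n\). We obtain \(h=\sum_{k<M}a_k\chi_k\) with \(|a_k|=M^{-1/2}\) and \(h^*\geq cn\) everywhere.

\emph{Boundedness.}
On \(K_p\), a polynomial with these frequencies is constant on each of \(M\) cells. On \(\T\), Bernstein's inequality bounds its supremum by twice its maximum over \(7M\) equally spaced points. Hence \eqref{eq:Spencer} gives signs such that \(P_0=\sum_k\sigma_ka_k\chi_k\) satisfies \(\|P_0\|_\infty\leq C\). This is Spencer's construction of Rudin--Shapiro polynomials \cite{S85}. Order \(P_0\) by listing first the terms with \(\sigma_k=1\) and then the others, each group in the order of \(h\). Every interval sum of \(h\) is a difference of two interval sums of \(P_0\). Thus \(P_0^*\geq h^*/2\).

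\emph{Decreasing order.}
Multiply the \(l\)-th term of \(P_0\) by \(1+(M-l)/M^2\), and call the result \(P_1\). This changes any sum of terms by at most one. The moduli now decrease strictly, so each interval sum is a difference of two threshold sums. Therefore \(\|P_1\|_\infty\leq C\) and \(T^*P_1\geq h^*/4-1\) everywhere.

Given \(N\), take the largest \(n=2^i\) for which the bound \(\log M\leq C\ell(n)\) guarantees \(M\leq N\). Then \(n\geq c\rho_G(N)\). Normalize \(P_1\) and move it to \(G\) by Lemmas~\ref{lem:pull} and~\ref{lem:dual}.
\end{proof}

\section{Generic divergence and consequences}\label{sec:category}

\subsection{The category argument}

We follow the scheme of \cite[Section~5]{N26}, with compactness replacing the measure estimates.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Let \(Y\) be the Banach space of \(f\in C(G)\) with \(\widehat f=0\) on \(F\). Let \(U_m\) consist of those \(f\in Y\) such that every \(x\in G\) admits a \(\delta\in(0,1/m)\) with
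\begin{equation}\label{eq:Um}
 |T_\delta f(x)|>m\,w(N_f(\delta)).
\end{equation}
Then \(\D_w(G)\cap Y=\bigcap_mU_m\). By Baire's theorem it suffices to show that each \(U_m\) is open and dense.

\emph{Openness.}
Let \(f\in U_m\). By compactness, finitely many thresholds serve all points \(x\), with a uniform positive margin in \eqref{eq:Um}. The coefficient moduli accumulate only at zero. We may therefore lower each threshold slightly, without changing the selected frequencies, so that it has positive distance from all the moduli. A small uniform perturbation of \(f\) then leaves the selected frequencies unchanged and changes these finitely many sums uniformly little.

\emph{Density.}
Polynomials are dense in \(Y\), since one can approximate by a polynomial and then delete its terms in \(F\). Fix a polynomial \(g\in Y\). Let \(0<\varepsilon<1/m\) be smaller than all its nonzero coefficient moduli. Choose \(N\) large, with \(w(N)/\rho_G(N)\) small and at least twice the number of terms of \(g\). Proposition~\ref{prop:bounded} gives \(P\) with at most \(N/2\) terms, \(\|P\|_\infty\leq1\), and \(T^*P\geq c\rho_G(N)\). Since \(\widehat G\) is infinite, some character \(\eta\) moves the spectrum of \(P\) away from \(F\) and from the spectrum of \(g\).

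Put \(f=g+\varepsilon\eta P\). For \(\delta\leq\varepsilon\) we have \(T_\delta f=g+\varepsilon\eta T_{\delta/\varepsilon}P\) and \(N_f(\delta)\leq N\). Hence every \(x\) admits such a \(\delta\) with
\[
 |T_\delta f(x)|\geq c\varepsilon\rho_G(N)-\|g\|_\infty.
\]
For a suitable \(N\), the right side exceeds \(m\,w(N)\). Thus \(f\in U_m\) and \(\|f-g\|_\infty\leq\varepsilon\).

(2) We may assume that the spectrum of \(f\) is infinite. List its terms \(a_k\gamma_k\) by decreasing modulus. By the Menshov--Rademacher theorem, \(\sum_ka_k\gamma_k/\log(k+1)\) converges almost everywhere. Kronecker's lemma then gives \(T_\delta f=o(\log N_f(\delta))\) almost everywhere.
\end{proof}

\subsection{Weyl multipliers}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
If (1) fails, the Menshov--Rademacher theorem excludes (2). Assume (1). Choose large integers \(N_j\geq2N_{j-1}+2\) with \(w(N_j)\leq j^{-4}\log^2N_j\). Proposition~\ref{prop:allG} gives \(f_j\) with at most \(N_j/2\) terms, \(\|f_j\|_2\leq1\), and \(\mu\{f_j^*\geq c\log N_j\}\geq c\).

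Let the points \(y_j\in G\) be independent and uniform. For each \(x\), the Borel--Cantelli lemma shows that almost surely \(f_j^*(x+y_j)\geq c\log N_j\) for infinitely many \(j\). By Fubini's theorem, we can fix the \(y_j\) so that this holds for almost every \(x\).

Write down successively the terms of the ordered polynomials
\[
 \frac j{\log N_j}\,\eta_j(x)f_j(x+y_j),\qquad j=1,2,\ldots,
\]
choosing the characters \(\eta_j\) so that no frequency is repeated. If \(\widehat G\) is countable, insert after each block the first unused character, with coefficient zero. The \(j\)-th block ends at an index at most \(N_j\), so \(\sum_k|a_k|^2w(k)\leq\sum_jj^{-2}<\infty\). At almost every point, for infinitely many \(j\), two partial sums differ by at least \(cj\).
\end{proof}

\subsection{Scope and consequences}

As in \cite{N26}, the spectrum can be confined to a subgroup.

\begin{corollary}
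Let \(\Lambda\subseteq\widehat G\) be an infinite subgroup, let \(F\subseteq\widehat G\) be finite, and put \(H=G/\Lambda^\perp\). If \(\liminf w(N)/\rho_H(N)=0\), then \(\D_w(G)\) contains functions of arbitrarily small norm with spectrum in \(\Lambda\setminus F\).
\end{corollary}

\begin{proof}
The dual of \(H\) is \(\Lambda\). Apply Theorem~\ref{thm:main} on \(H\) and compose with the quotient map, which preserves the nonzero coefficients and the threshold sums.
\end{proof}

The finite results also settle two questions recorded in \cite[Section~1]{Ka20}. Karagulyan asked whether the weak \(L^2\) norm below is \(O(\sqrt{\log N})\) for the trigonometric system. Kashin asked whether the \(L^2\) norm in \((x,y)\) of \(\max_{m\leq N}|\sum_{k\leq m}\phi_k(x)\phi_k(y)|\) is \(o(\sqrt N\log N)\), uniformly over orthonormal systems. Both answers are negative.

\begin{corollary}
\begin{enumerate}
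\item For the first \(N\) trigonometric or Walsh functions, the largest \(L^2\to L^{2,\infty}\) norm of the maximal partial sum operator, over all orderings, is comparable to \(\log N\).
\item For arbitrarily large \(N\), the first \(N\) Walsh functions have an ordering \(\phi_1,\ldots,\phi_N\) with
\[
 \iint\max_{m\leq N}\Bigl|\sum_{k\leq m}\phi_k(x)\phi_k(y)\Bigr|\,d\mu(x)\,d\mu(y)\geq c\sqrt N\log N.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from \eqref{eq:MR}, Theorem~\ref{thm:finite} and Proposition~\ref{prop:allG}.

For (2), take \(p=2\) in Theorem~\ref{thm:finite} and put \(N=2^d\). This tends to infinity with \(n\), since \(f^*\leq\sqrt N\). For a fixed order, \(\|f^*\|_1\) is a seminorm of the coefficient vector. Splitting that vector into four nonnegative parts, we see that the seminorm is at least \(cn\) somewhere on the cube \([0,N^{-1/2}]^N\), and hence at a vertex \(N^{-1/2}1_S\). List the elements of \(S\) first, and use \(\phi_k(x)\phi_k(y)=\phi_k(x+y)\).
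\end{proof}

\begin{remark}
We have not determined whether Theorem~\ref{thm:main}(1) holds with \(\log N\) on groups that are not of Walsh type, in particular on the circle. The loss occurs only in Proposition~\ref{prop:circle}, where keeping the coefficients of comparable size costs a power of \(n\) in each of the \(O(n)\) coordinates. A proof of that proposition with \(\log M\leq Cn\) would give the exact rate on every infinite compact abelian group.
\end{remark}

\begin{thebibliography}{99}
\bibitem{B80}
S.~V. Bochkarev, \emph{Rearrangements of Fourier--Walsh series},
Math. USSR-Izv. \textbf{15} (1980), 259--275.
\bibitem{D10}
C.~Demeter, \emph{Singular integrals along \(N\) directions in \(\mathbb R^2\)},
Proc. Amer. Math. Soc. \textbf{138} (2010), 4433--4442.
\bibitem{Ka20}
G.~A. Karagulyan, \emph{On Weyl multipliers of the rearranged trigonometric system},
Sb. Math. \textbf{211} (2020), 1704--1736.
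\bibitem{Ka26}
G.~A. Karagulyan, \emph{On UC-multipliers for multiple trigonometric systems},
arXiv:2601.10360, 2026.
\bibitem{KS89}
B.~S. Kashin and A.~A. Saakyan, \emph{Orthogonal Series},
American Mathematical Society, Providence, RI, 1989.
\bibitem{K96}
T.~W. K\"orner, \emph{Divergence of decreasing rearranged Fourier series},
Ann. of Math. (2) \textbf{144} (1996), 167--180.
\bibitem{K99}
T.~W. K\"orner, \emph{Decreasing rearranged Fourier series},
J. Fourier Anal. Appl. \textbf{5} (1999), 1--19.
\bibitem{K06}
T.~W. K\"orner, \emph{Hard summation, Olevskii, Tao and Walsh},
Bull. Lond. Math. Soc. \textbf{38} (2006), 705--729.
\bibitem{L26}
M.~Lewko, \emph{On Kolmogorov's rearrangement problem and Garsia's conjecture},
arXiv:2609.18491, 2026.
\bibitem{N26}
M.~Nielsen, \emph{Divergence of decreasing rearranged Fourier series on every infinite compact abelian group},
arXiv:2609.03506, 2026.
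\bibitem{O75}
A.~M. Olevskii, \emph{Fourier Series with Respect to General Orthogonal Systems},
Springer-Verlag, Berlin--New York, 1975.
\bibitem{S85}
J.~Spencer, \emph{Six standard deviations suffice},
Trans. Amer. Math. Soc. \textbf{289} (1985), 679--706.
\bibitem{St61}
E.~M. Stein, \emph{On limits of sequences of operators},
Ann. of Math. (2) \textbf{74} (1961), 140--170.
\bibitem{U64}
P.~L. Ul'yanov, \emph{Solved and unsolved problems in the theory of trigonometric and orthogonal series},
Russian Math. Surveys \textbf{19} (1964), no.~1, 1--62.
\end{thebibliography}
\end{document}
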